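# Tuning the lasso by $C_p$ is nearly optimal for every design

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zou, Hastie and Tibshirani proved that, at a fixed penalty level, the number of nonzero lasso coefficients is unbiased for the degrees of freedom. They proposed minimizing the resulting $C_p$ statistic over the whole path. We prove that this procedure works under Gaussian noise, for every design matrix and every mean. Its loss is at most $1+\varepsilon$ times the smallest loss on the path, plus $O_\varepsilon(\sigma^2(\log p\,\log\log p)^2)$. The exponent 2 is optimal, even for standardized designs of full column rank. The regret per observation vanishes uniformly if and only if $\log p=o(n)$. The main step is a form of Stein's identity that holds simultaneously at all points of the path. It also controls the degrees of freedom of the lasso under any data-driven tuning rule.

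## 1. The problem and previous work

We observe $y=\mu+\sigma z$ with $z\sim N(0,I_n)$. The mean $\mu$ is arbitrary, and $X$ is an arbitrary fixed $n\times p$ matrix of rank $k\ge1$. For $\lambda\ge0$ the lasso fit is $\hat\mu_\lambda=X\hat\beta_\lambda$, where
$$\hat\beta_\lambda\in\arg\min_\beta\ \tfrac12\|y-X\beta\|^2+\lambda\|\beta\|_1 .$$
The fit is unique. Call a solution *basic* if its active columns are linearly independent. A basic solution always exists [7, 14]. Let $d_\lambda$ be its number of nonzero coefficients. If there are several basic solutions, statements about "all $\lambda$" and minima over $\lambda$ range over all of them.

Zou, Hastie and Tibshirani [15] proved, for $k=p$, that $d_\lambda$ is unbiased for the degrees of freedom at each fixed $\lambda$. This was extended to all $X$ in [7, 14]. Their purpose was to choose $\lambda$ by
$$\hat\lambda\in\arg\min_{\lambda\ge0}C_p(\lambda),\qquad C_p(\lambda)=\|y-\hat\mu_\lambda\|^2+2\sigma^2d_\lambda .$$
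They write that this choice "essentially achieves the optimal prediction risk as if the ideal tuning parameter were given in advance" [15, §2.4].

Unbiasedness at each fixed $\lambda$ does not imply this. The function $d_\lambda$ is discontinuous and not monotone, and its knots are random. The path can have $(3^p+1)/2$ segments [10], and the minimization searches all of them for downward fluctuations.

The best previous results that I know of are the following.

* **Linear smoothers.** Optimality of $C_p$ for ridge regression and ordered smoothers is due to Li [9] and Kneip [8]. Tibshirani and Rosset [13] posed the general problem of bounding the excess degrees of freedom caused by tuning. Cauchois, Ali and Duchi [3] bounded it for finite families of linear smoothers.
* **Special designs.** Donoho and Johnstone [6] treated orthogonal $X$, with errors of order $\sqrt n$ up to logarithms. Miolane and Montanari [11] proved uniform consistency of $C_p$ for i.i.d. Gaussian designs with $n\asymp p$, for $\lambda$ in a fixed compact interval.
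* **Arbitrary designs.** Bellec and Zhang [2] computed the mean squared error of Stein's risk estimate at a fixed $\lambda$. They also proved oracle inequalities for a fixed finite list of Lipschitz estimators, with a remainder that grows with the length of the list. Barnhard [1] treats parametrized families under smoothness conditions.
* **Cross-validation.** Rates of convergence for cross-validated lassos are proved in [4, 5]. These are not comparisons with the best point on the path.

None of these gives even consistency of the procedure of [15] for a general design.

## 2. Results

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line, and
$$b=\log(4p).$$
Let $\mu_X$ be the projection of $\mu$ onto the column space of $X$, and put
$$L_\lambda=\frac{\|\hat\mu_\lambda-\mu_X\|^2}{\sigma^2},\qquad \Delta_\lambda=\frac{\langle z,\hat\mu_\lambda-\mu_X\rangle}{\sigma}-d_\lambda .$$
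The loss $\|\hat\mu_\lambda-\mu\|^2/\sigma^2$ exceeds $L_\lambda$ by a nonnegative constant, so the oracle inequalities below also hold for it. The theorem of [15] says that $\mathbb E\Delta_\lambda=0$ for fixed $\lambda$. Expanding the square gives
$$C_p(\lambda)/\sigma^2=\|y-\mu_X\|^2/\sigma^2+L_\lambda-2\Delta_\lambda. \tag{1}$$

**Theorem 1 (Stein's identity along the whole path).** Let $x\ge0$ and $U_\lambda=b+x+\log(1+L_\lambda)$. With probability at least $1-e^{-x}$, simultaneously for all $\lambda\ge0$,
$$|\Delta_\lambda|\le C\Big\{\sqrt{(L_\lambda+d_\lambda)U_\lambda}+U_\lambda+\sqrt{b\,d_\lambda}\,\log(1+d_\lambda/b)\Big\}, \tag{2}$$
$$d_\lambda\le C(bL_\lambda+b+x), \tag{3}$$
$$|\Delta_\lambda|\le C\Big\{b\sqrt{L_\lambda}\,\log(e+L_\lambda)+\sqrt{bL_\lambda x}+b+x\Big\}. \tag{4}$$

**Corollary 2 (degrees of freedom after tuning).** Let $\tilde\lambda$ be any data-driven, possibly randomized, penalty level. Put $R=\mathbb EL_{\tilde\lambda}$, $D=\mathbb Ed_{\tilde\lambda}$ and $\mathrm{df}=\sum_i\operatorname{cov}((\hat\mu_{\tilde\lambda})_i,y_i)/\sigma^2$. Then $\mathrm{df}-D=\mathbb E\Delta_{\tilde\lambda}$, and
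$$\mathbb E|\Delta_{\tilde\lambda}|\le C\Big\{\sqrt{(R+D)(b+\log(1+R))}+b+\sqrt{bD}\,\log(e+D/b)\Big\}, \tag{5}$$
$$\mathbb E|\Delta_{\tilde\lambda}|\le Cb\big\{1+\sqrt R\,\log(e+R)\big\}. \tag{6}$$

This covers $C_p$, BIC, cross-validation, and stopping at a given step of the lasso path. For $\tilde\lambda=\hat\lambda$ it bounds the excess degrees of freedom of [13].

**Theorem 3 (oracle inequality).** For $0<\varepsilon\le1$ and $x\ge0$ let
$$\mathcal R(\varepsilon,x)=\varepsilon^{-1}\big(b^2\log^2(eb/\varepsilon)+bx\big).$$

(a) With probability at least $1-e^{-x}$,
$$L_{\hat\lambda}\le(1+\varepsilon)\min_{\lambda\ge0}L_\lambda+C\,\mathcal R(\varepsilon,x). \tag{7}$$
Consequently $\mathbb EL_{\hat\lambda}\le(1+\varepsilon)\,\mathbb E\min_\lambda L_\lambda+C\,\mathcal R(\varepsilon,0)$.

(b) $\ \mathbb E\big(L_{\hat\lambda}-\min_\lambda L_\lambda\big)\le C\sqrt{bk}\,\log(e+k/b)$.

(c) Suppose $\sigma^2$ is replaced in $C_p$ by any estimator $\hat\sigma^2$. Then (7) holds with probability at least $1-e^{-x}-\mathbb P(|\hat\sigma^2/\sigma^2-1|>c\varepsilon/b)$.

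(d) Suppose $\mu=\mu_X$ and $n\ge Cb^2(1+x)/\varepsilon^2$. Minimize $\mathrm{GCV}(\lambda)=\|y-\hat\mu_\lambda\|^2/(1-d_\lambda/n)^2$ over $\{\lambda:d_\lambda\le c\varepsilon n/b\}$. With probability at least $1-2e^{-x}$, the minimizer satisfies (7) with the minimum taken over the same set.

So the claim in [15] holds with leading constant one whenever the oracle risk $\inf_\lambda\mathbb EL_\lambda$ is of larger order than $(\log p\,\log\log p)^2$. No sparsity, eigenvalue or normalization condition is needed. The next theorem shows that the claim can fail just below this scale.

**Theorem 4 (lower bounds).**

(a) For every large $p$ there are a design with $p$ linearly independent unit-norm columns and a mean $\mu=X\beta^*$, where $\beta^*$ has one nonzero entry, such that
$$\inf_\lambda\mathbb EL_\lambda\le C\log p\qquad\text{and}\qquad \mathbb EL_{\hat\lambda}\ge c\Big(\frac{\log p}{\log\log p}\Big)^2 .$$

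(b) Whenever $\min(n,\log p)\ge C$, there is an $n\times p$ design such that, for $\mu=0$, we have $\min_\lambda L_\lambda=0$ and $\mathbb EL_{\hat\lambda}\ge c\min(n,\log p)$.

For fixed $\varepsilon$, the best possible remainder in the risk bound of Theorem 3(a) is therefore $(\log p)^{2+o(1)}$. The exact power of $\log\log p$ remains open. Theorems 3(b) and 4(b) also give an exact threshold: as $n\to\infty$ with $p=p_n$,
$$\sup_{X,\mu}\ \frac1n\,\mathbb E\big(L_{\hat\lambda}-\min_\lambda L_\lambda\big)\to0\quad\Longleftrightarrow\quad\frac{\log p}{n}\to0 .$$

**Idea of the proof.** A small-ball estimate shows that two fits on the path at distance $e^{-\ell}$ have Jacobians at squared Frobenius distance $O(1+bd/\ell)$. The relevant part of the path has metric entropy $O(\ell)$ at that scale. These two quantities balance in a chaining argument, and each doubling of $\ell$ costs $\sqrt{bd}$. Our nets depend on $y$, so we replace the usual union bound by a count of preimages under a Gaussian change of variables.

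## 3. Proof of Theorem 1

Rescale so that $\sigma=1$. The lasso, $L_\lambda$ and $\Delta_\lambda$ depend only on the projections of $y$ and $\mu$ onto the column space. In this section we may therefore assume $n=k\le p$ and $\mu=\mu_X$.

Write $f_\lambda(y)=\hat\mu_\lambda$ and $r_\lambda(y)=y-f_\lambda(y)$. We use three standard consequences of the optimality conditions $X^\top r_\lambda\in\lambda\,\partial\|\hat\beta_\lambda\|_1$ (see [14]).

**(F1)** The map $r_\lambda$ is the Euclidean projection onto $\lambda K$, where $K=\{u:\|X^\top u\|_\infty\le1\}$. Both $r_\lambda$ and $f_\lambda$ are 1-Lipschitz in $y$ and continuous in $\lambda$. We have $r_0=0$, and $r_\lambda(y)=y$ for $\lambda\ge\|X^\top y\|_\infty$. The optimal value $\Phi_\lambda(y)$ of the lasso problem is a Moreau envelope, and $\nabla\Phi_\lambda=r_\lambda$.

**(F2)** By monotonicity of the subdifferential,
$$\langle\lambda'r_\lambda(y)-\lambda r_{\lambda'}(y'),\ f_\lambda(y)-f_{\lambda'}(y')\rangle\ge0 .$$

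**(F3)** A basic solution with support $S$ and signs $s$ gives $f_\lambda(y)=Py-\lambda w$. Here $P$ is the projection onto the span of $X_S$, it has rank $|S|$, and $w=X_S(X_S^\top X_S)^{-1}s$. Call $(P,w)$ a *piece*. There are at most $(2p)^d=2^{-d}e^{bd}$ pieces of rank $d$.

Two Lipschitz maps have the same Jacobian almost everywhere on the set where they agree. So for fixed $\lambda$ and almost every $y$, every basic solution has $P=\nabla f_\lambda(y)$.

### 3.1 Nearby fits have nearby Jacobians

**Lemma 5.** With probability at least $1-e^{-x}$, the following holds for all $\lambda,\lambda'$ and all $\ell\ge2b+x+2$. Let $P,P'$ be the projections of basic solutions at $\lambda,\lambda'$, with ranks $d,d'$. If $\|f_\lambda(y)-f_{\lambda'}(y)\|\le e^{-\ell}$, then
$$|d-d'|\le\|P-P'\|_F^2\le6+4bd/\ell .$$

*Proof.* Put $V=\|P-P'\|_F^2=d+d'-2\operatorname{tr}(PP')$. Since $\operatorname{tr}(PP')\le\min(d,d')$, we have $V\ge|d-d'|$.

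Fix two pieces $(P,w)$ and $(P',w')$ with $V>2$. Let $\Pi$ be the projection onto $\{w,w'\}^\perp$, and let $A=\Pi(P-P')$. The singular values $s_i$ of $A$ lie in $[0,1]$, and $\sum s_i^2\ge V-2$. Whenever these pieces represent $f_\lambda(y)$ and $f_{\lambda'}(y)$,
$$\|f_\lambda(y)-f_{\lambda'}(y)\|\ge\|Ay\|.$$
The right side does not involve $\lambda$ or $\lambda'$.

For $0<\delta\le1$, Bernoulli's inequality gives $1+s_i^2/\delta^2\ge\delta^{-2s_i^2}$. Hence, whatever the mean of $y$,
$$\mathbb P(\|Ay\|\le\delta)\le\sqrt e\ \mathbb Ee^{-\|Ay\|^2/(2\delta^2)}\le\sqrt e\prod_i(1+s_i^2/\delta^2)^{-1/2}\le\sqrt e\ \delta^{V-2}.$$
Choose $\delta$ so that $\delta^{V-2}=\exp(-b(d+d')-x-2)$. By (F3), these probabilities sum over all pairs of pieces to at most $4e^{-3/2}e^{-x}\le e^{-x}$.

Outside the union of these events, the hypothesis of the lemma implies
$$V\le2+\frac{b(d+d')+x+2}{\ell}\le3+\frac{2bd}{\ell}+\frac V2 ,$$
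where we used $d'\le d+V$. ∎

### 3.2 A change of variables

For a Lipschitz map $g:\mathbb R^n\to\mathbb R^n$ put
$$\mathcal S(g)=\langle z,g(y)\rangle-\operatorname{div}g(y),\qquad Q(g)=\|g(y)\|^2+\|\nabla g(y)\|_F^2 .$$
The next lemma is a finite-dimensional case of the classical formula for nonlinear transformations of Gaussian measure (cf. [12]).

**Lemma 6.** Let $g$ be 1-Lipschitz with almost everywhere symmetric Jacobian, and let $|\theta|\le1/2$. Then $T=\mathrm{id}-\theta g$ is a bijection, and for every Borel set $E$,
$$\mathbb E\big[\mathbf 1_E(y)\,e^{\theta\mathcal S(g)-\theta^2Q(g)}\big]\le\mathbb P(y\in T(E)).$$

*Proof.* By the contraction principle, $T$ is a bi-Lipschitz bijection. Changing variables gives
$$\mathbb P(y\in T(E))=\mathbb E\big[\mathbf 1_E(y)\,e^{\theta\langle z,g\rangle-\theta^2\|g\|^2/2}\det(I-\theta\nabla g)\big].$$
Apply $\log(1-t)\ge-t-t^2$, valid for $|t|\le1/2$, to the eigenvalues of $\theta\nabla g$. ∎

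The lemma applies to $g=f_\lambda-\mu$. It also applies to $g=f_\lambda-f_a$, whose Jacobian is a difference of two orthogonal projections and so has norm at most 1.

### 3.3 Preimages form monotone curves

Given a curve $(y_\lambda)_{\lambda\ge0}$ in $\mathbb R^n$, write $u_\lambda=r_\lambda(y_\lambda)$. Call the curve *tame with clock* $\Theta:[0,\infty)\to\mathbb R$ if, for all $\lambda<\lambda'$,
$$\|y_{\lambda'}-y_\lambda\|^2\le\|u_{\lambda'}-u_\lambda\|^2\le2\big(\Theta(\lambda')-\Theta(\lambda)\big).$$

**Lemma 7.** Fix $v\in\mathbb R^n$, $a\ge0$ and $|\theta|\le1/16$. The following curves are tame.

1. The constant curve $y_\lambda=v$, with clock $\|u_\lambda\|^2$.
2. The solution of $y_\lambda-\theta(f_\lambda(y_\lambda)-\mu)=v$, with clock $\|u_\lambda\|^2$.
3. The solution of $y_\lambda-\theta(f_\lambda(y_\lambda)-f_a(y_\lambda))=v$, with clock
$$\Theta(\lambda)=\|u_\lambda\|^2+\theta\|u_\lambda-r_a(y_\lambda)\|^2+2\Phi_a(v)-2\Phi_a(y_\lambda).$$

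*Proof.* We begin with case 3. Use unprimed letters at $\lambda$ and primed letters at $\lambda'>\lambda$. Put $e=u-r_a(y)$, so that $y=v-\theta e$. Put $\phi=y-u=f_\lambda(y)$ and $\delta=\|u'-u\|$. Since $\|e'-e\|\le\delta+|\theta|\,\|e'-e\|$,
$$\|e'-e\|\le16\delta/15,\qquad\|y'-y\|\le\delta/15 .$$
Now $\phi-\phi'=(u'-u)-(y'-y)$, so $\langle u'-u,\phi-\phi'\rangle\ge0$. Together with (F2) this gives
$$\lambda'\langle u,\phi-\phi'\rangle\ge\lambda\langle u',\phi-\phi'\rangle\ge\lambda\langle u,\phi-\phi'\rangle .$$
Therefore $\langle u,\phi-\phi'\rangle\ge0$. Next we have
$$\begin{aligned}
\|u'\|^2-\|u\|^2&=2\langle u,u'-u\rangle+\delta^2,\\
\theta\|e'\|^2-\theta\|e\|^2&=-2\langle e,y'-y\rangle+\theta\|e'-e\|^2,\\
-2\Phi_a(y')+2\Phi_a(y)&\ge-2\langle r_a(y),y'-y\rangle-\|y'-y\|^2 .
\end{aligned}$$
The last line holds because $\nabla\Phi_a=r_a$ is 1-Lipschitz. Adding the three lines,
$$\Theta(\lambda')-\Theta(\lambda)\ge2\langle u,\phi-\phi'\rangle+\big(1-\tfrac{17}{225}\big)\delta^2\ge\delta^2/2 .$$
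This proves case 3. Case 1 is the special case $\theta=0$.

In case 2, $v-\theta\mu=u_\lambda+(1-\theta)f_\lambda(y_\lambda)$, and $f_\lambda(y_\lambda)$ is an outer normal to $\lambda K$ at $u_\lambda$. So $u_\lambda=r_\lambda(v-\theta\mu)$ and $y_\lambda=(v-\theta\mu-\theta u_\lambda)/(1-\theta)$. The claim now follows from case 1 at the point $v-\theta\mu$. ∎

### 3.4 Adaptive nets

**Lemma 8.** Let $\rho\ge1$ and $1/\eta\ge\max(100,n,\rho)$. There are a finite deterministic set $\Gamma\subset[0,\infty)$ and subsets $\mathcal A(y)\subset\mathcal A^+(y)\subset\Gamma$, measurable in $y\in\mathbb R^n$, with the following properties.

(a) $\|r_t(y)\|\le3\rho$ for $t\in\mathcal A(y)$, and $\|r_t(y)\|\le4\rho$ for $t\in\mathcal A^+(y)$.

(b) If $\|y-v\|\le\eta/4$, then $\mathcal A(y)\subset\mathcal A^+(v)$.

(c) If $\|y-\mu\|\le\rho$ and $\|r_\lambda(y)\|\le2\rho$, then $\|f_t(y)-f_\lambda(y)\|\le\eta$ for some $t\in\mathcal A(y)$.

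(d) Let $(y_\lambda)$ be tame with clock $\Theta$, and let $\mathcal T\subset\{t:t\in\mathcal A^+(y_t)\}$. If $\Theta(\mathcal T)$ lies in an interval of length $16\rho^2$, then $|\mathcal T|\le\eta^{-8}$.

*Proof.* **Construction.** Let $\mathbb B$ be the closed ball of radius $\rho$ about $\mu$, and let $\Lambda=\max_{y\in\mathbb B}\|X^\top y\|_\infty$. Take an $\eta/8$-net of $\mathbb B$ with at most $(1+16\rho/\eta)^n\le\eta^{-3n}$ points. Call the multiples of $\eta^2/8$ in $[0,9\rho^2]$ *marks*. There are at most $\eta^{-5}$ marks.

For each net point $y^\circ$ and each mark, choose one $t\in[0,\Lambda]$ at which $\|r_t(y^\circ)\|^2$ equals that mark, if such a $t$ exists. Add $0$, $\Lambda$ and arbitrary further points to obtain
$$\Gamma=\{0=t_0<\dots<t_{2^H}=\Lambda\},\qquad H\le2+8n\log_2(1/\eta)\le\eta^{-2}.$$

The intervals $[t_{i2^h},t_{(i+1)2^h}]$, of height $0\le h\le H$, form a binary tree. Each interior point $t\in\Gamma$ is the splitting point of exactly one of them, which we call $I_t$. For an interval $I$ define
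$$\operatorname{osc}(I,y)=\sup_{\lambda,\lambda'\in I}\|r_\lambda(y)-r_{\lambda'}(y)\|.$$
This is 2-Lipschitz in $y$. Set
$$\begin{aligned}
\mathcal A(y)&=\{0\}\cup\{t:\operatorname{osc}(I_t,y)>\eta,\ \|r_t(y)\|\le3\rho\},\\
\mathcal A^+(y)&=\{0\}\cup\{t:\operatorname{osc}(I_t,y)>\eta/2,\ \|r_t(y)\|\le4\rho\}.
\end{aligned}$$
Properties (a) and (b) are immediate.

**Property (c).** We may assume $\lambda\le\Lambda$. Let $I$ be a leaf containing $\lambda$, and let $y^\circ$ be a net point within $\eta/8$ of $y$. The function $t\mapsto\|r_t(y^\circ)\|^2$ is continuous, and it is nondecreasing by Lemma 7(1). Its value at $\lambda$ is at most $8\rho^2$. No mark lies strictly between its values at the endpoints of $I$, so it increases by at most $\eta^2/8$ on $I$. Lemma 7(1) gives $\operatorname{osc}(I,y^\circ)\le\eta/2$, and hence $\operatorname{osc}(I,y)\le\eta$.

Let $I'\supset I$ be the largest tree interval with $\operatorname{osc}(I',y)\le\eta$. If $I'$ is the root, take $t=0$. Otherwise take the splitting point of its parent. This point is an endpoint of $I'$ and belongs to $\mathcal A(y)$.

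**Property (d).** Let $t^1<\dots<t^m$ be the nonzero points of $\mathcal T$ whose intervals have a given height. For $1<i<m$ put $t=t^i$ and $\delta_i=\Theta(t^{i+1})-\Theta(t^{i-1})$. Since $I_t\subset[t^{i-1},t^{i+1}]$, every $\lambda\in I_t$ satisfies
$$\|r_\lambda(y_t)-r_t(y_t)\|\le\|y_t-y_\lambda\|+\|u_\lambda-u_t\|\le2\sqrt{2\delta_i}.$$
Thus $\eta/2<\operatorname{osc}(I_t,y_t)\le4\sqrt{2\delta_i}$, so $\delta_i>\eta^2/128$. Also $\sum_i\delta_i\le32\rho^2$. Hence $m\le2+4096\rho^2/\eta^2\le\eta^{-6}/2$. Summing over the $H$ heights and adding the point $0$ proves (d). ∎

### 3.5 Chaining

Fix $x\ge0$ and set
$$\rho=e^{b+x},\qquad\ell_j=2^j(2b+x+5),\qquad\eta_j=e^{-\ell_j}\quad(j\ge0).$$
Let $\Gamma_j,\mathcal A_j,\mathcal A_j^+$ be given by Lemma 8 for $(\rho,\eta_j)$. We define *links*, indexed by their grid points.

* A link of level 0 is $g=f_t-\mu$ with $t\in\Gamma_0$. It is *active at* $y$ if $t\in\mathcal A_0(y)$.
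* A link of level $j\ge1$ is $g=f_t-f_a$ with $a\in\Gamma_{j-1}$ and $t\in\Gamma_j$. It is active at $y$ if $a\in\mathcal A_{j-1}(y)$, $t\in\mathcal A_j(y)$ and $\|g(y)\|\le2\eta_{j-1}$.

**Lemma 9.** With probability at least $1-2e^{-x}$, we have $\|z\|\le\rho$, and every active link $g$ of every level $j$ satisfies
$$|\mathcal S(g)|\le C\Big(\sqrt{Q(g)\,\ell_j}+\ell_j\Big).$$

*Proof.* Fix $j$ and $|\theta|\le1/16$. Let $E_g$ be the set where $g$ is active, and let $T_g=\mathrm{id}-\theta g$. We claim that each $v\in\mathbb R^n$ lies in $T_g(E_g)$ for at most $e^{12\ell_j}$ links of level $j$.

For $j=0$, use the curve of Lemma 7(2). The links in question have $t\in\mathcal A_0(y_t)$, so their clock values lie in $[0,9\rho^2]$. By Lemma 8(d) there are at most $e^{8\ell_0}$ of them.

For $j\ge1$, suppose $v=T_g(y)$ with $y\in E_g$. Then $\|v-y\|\le\eta_{j-1}/8$, so $a\in\mathcal A^+_{j-1}(v)$. Lemma 8(d) for the constant curve leaves at most $\eta_{j-1}^{-8}$ choices of $a$.

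Fix such an $a$ and use the curve of Lemma 7(3). If the link $(a,t)$ is active at $y_t$, then $\|u_t\|\le3\rho$ and $\|u_t-r_a(y_t)\|\le2\eta_{j-1}$. Moreover $\|\nabla\Phi_a\|\le4\rho$ on the segment from $y_t$ to $v$, which has length at most $\eta_{j-1}/8$. Hence $\Theta(t)\in[-\rho^2,10\rho^2]$, and Lemma 8(d) leaves at most $\eta_j^{-8}$ choices of $t$. Since $\eta_{j-1}^{-8}\eta_j^{-8}=e^{12\ell_j}$, the claim follows.

Summing Lemma 6 over the links of level $j$ now gives
$$\mathbb E\sum_g\mathbf 1_{E_g}(y)\,e^{\theta\mathcal S(g)-\theta^2Q(g)}\le\mathbb E\sum_g\mathbf 1_{T_g(E_g)}(y)\le e^{12\ell_j}.$$
By Markov's inequality, except with probability $|\theta|e^{-\ell_j}$, all active links of level $j$ satisfy
$$\theta\,\mathcal S(g)\le\theta^2Q(g)+13\ell_j+\log(1/|\theta|).$$
The exceptional probabilities sum to at most $e^{-x}$ over $j\ge0$ and $\theta=\pm2^{-i}$, $i\ge4$. Also $\mathbb P(\|z\|>\rho)\le n/\rho^2\le e^{-x}$.

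When $\|z\|\le\rho$, an active link has $Q(g)\le16\rho^2+n\le e^{C\ell_0}$. Choose $\theta$ with the sign of $\mathcal S(g)$ and with $|\theta|$ within a factor 2 of $\min\{1/16,\sqrt{\ell_j/Q(g)}\}$. Then $\log(1/|\theta|)\le C\ell_j$, and the bound follows. ∎

**Proof of (2).** Work on the events of Lemmas 5 and 9. Discard also the null set where $\nabla f_t(y)$ differs from the projection of some basic solution at one of the countably many grid points. The remaining event has probability at least $1-3e^{-x}$.

Take any $\lambda$ with $L=L_\lambda\le\rho^2$, and a basic solution with projection $P$ of rank $d$. Then $\|r_\lambda(y)\|\le\|z\|+\sqrt L\le2\rho$. By Lemma 8(c) there are $t_j\in\mathcal A_j(y)$ with $\|f_{t_j}(y)-f_\lambda(y)\|\le\eta_j$. Writing $P_j=\nabla f_{t_j}(y)$, Lemma 5 gives
$$|d-\operatorname{tr}P_j|\le\|P-P_j\|_F^2\le6+4bd/\ell_j .$$
The links $g_0=f_{t_0}-\mu$ and $g_j=f_{t_j}-f_{t_{j-1}}$ are active. They satisfy $Q(g_0)\le C(L+d+1)$, and $Q(g_j)\le C(1+bd/\ell_j)$ for $j\ge1$. By Lemma 9,
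$$|\mathcal S(g_0)|\le C\big(\sqrt{(L+d)\ell_0}+\ell_0\big),\qquad|\mathcal S(g_j)|\le C\big(\sqrt{bd}+\ell_j\big)\quad(j\ge1).$$

Let $J$ be the least index with $\ell_J\ge\sqrt{bd}$. Then $J\le1+\log_2(1+d/b)$ and $\sum_{j=1}^J\ell_j\le4\sqrt{bd}$. By telescoping,
$$\Big|\Delta_\lambda-\sum_{j=0}^J\mathcal S(g_j)\Big|\le\|z\|\eta_J+|d-\operatorname{tr}P_J|\le7+4\sqrt{bd}.$$
This proves (2), with $b+x$ in place of $U_\lambda$, for all $\lambda$ such that $L_\lambda\le e^{2(b+x)}$.

Apply this result with $x+3+i$ in place of $x$, for every integer $i\ge0$. The total failure probability is at most $e^{-x}/2$. For a given $\lambda$, take $i=\lceil\log(1+L_\lambda)\rceil$. This proves (2).

**Proof of (3).** Let $\Pi_S$ be the projection onto the span of $X_S$ and $\mu$. Then $\mathbb Ee^{\|\Pi_Sz\|^2/4}\le2^{(|S|+1)/2}$. By a union bound, except with probability $e^{-x}/2$, we have $\|\Pi_Sz\|^2\le C(b|S|+b+x)$ for all $S$. Dropping the subscript $\lambda$,
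$$d\le\langle z,f-\mu\rangle+|\Delta|\le C\sqrt{L(bd+b+x)}+|\Delta|.$$
The first term on the right is at most $d/4+C(bL+b+x)$. Since $U\le b+x+L$ and $\sqrt t\log(1+t)=o(t)$ as $t\to\infty$, inequality (2) gives $|\Delta|\le d/4+C(L+b+x)$. Rearranging proves (3).

**Proof of (4).** Insert (3) into (2). The first two terms are at most $C(\sqrt{bLU}+U)$, which is bounded by the right side of (4). Let $\psi(t)=\sqrt t\log(1+t)$. This function is increasing, with $\psi(2t)\le3\psi(t)$ and $\psi(t)\le t$. So the third term satisfies
$$b\,\psi(d/b)\le Cb\big(\psi(L)+\psi(1+x/b)\big)\le C\big(b\,\psi(L)+b+x\big).\qquad∎$$

## 4. Proofs of Corollary 2 and Theorem 3

**Corollary 2.** The identity $\mathrm{df}-D=\mathbb E\Delta_{\tilde\lambda}$ follows from $\mathbb Ez=0$. Let $x^*$ be the least $x\ge0$ for which (2) and (4) hold at $\tilde\lambda$. Then $\mathbb P(x^*>x)\le e^{-x}$, so $\mathbb Ex^*\le1$. Take expectations in (2) and (4) with $x=x^*$. The Cauchy–Schwarz inequality, together with concavity of $\log(1+t)$ and $\log^2(e+t)$ on $[0,\infty)$, gives (5) and (6). ∎

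**Theorem 3(a) and (c).** On the event of Theorem 1, for all $\lambda$,
$$2|\Delta_\lambda|\le\tfrac{\varepsilon}{12}L_\lambda+C\mathcal R(\varepsilon,x). \tag{8}$$
To see this, let $L^\circ=\big(C'(b/\varepsilon)\log(eb/\varepsilon)\big)^2$ with $C'$ a large constant. If $L\ge L^\circ$, the first term of (4) is at most a small multiple of $\varepsilon L$. If $L<L^\circ$, bound $\log(e+L)$ by $C\log(eb/\varepsilon)$ and apply the AM–GM inequality. Apply AM–GM also to $\sqrt{bLx}$.

Let $\gamma=\hat\sigma^2/\sigma^2-1$, with $\gamma=0$ in part (a). By (1), the criterion divided by $\sigma^2$ equals a constant plus $L_\lambda-2\Delta_\lambda+2\gamma d_\lambda$. If $|\gamma|\le c\varepsilon/b$, then (3) and (8) give
$$|-2\Delta_\lambda+2\gamma d_\lambda|\le\tfrac\varepsilon3L_\lambda+C\mathcal R(\varepsilon,x).$$
Hence $(1-\varepsilon/3)L_{\hat\lambda}\le(1+\varepsilon/3)L_\lambda+C\mathcal R(\varepsilon,x)$ for every $\lambda$. This implies (7). Integrating the tail bound gives the statement in expectation.

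**Theorem 3(b).** Use the reduction of Section 3. We have $\|r_{\hat\lambda}\|^2\le C_p(0)\le2k$, so $L_{\hat\lambda}\le2\|z\|^2+4k$ and $\mathbb EL_{\hat\lambda}\le6k$. This settles the case $b\ge k$.

If $b<k$, let $\lambda^*$ minimize $L_\lambda$. By (1), $L_{\hat\lambda}-L_{\lambda^*}\le2|\Delta_{\hat\lambda}|+2|\Delta_{\lambda^*}|$. Apply (5) to both terms, using $R\le6k$, $D\le k$ and $\log(1+6k)\le Cb$.

**Theorem 3(d).** Let $Z=\|z\|^2\sim\chi^2_n$, in the original $n$ dimensions. Direct expansion gives
$$(1-d/n)^2\big(\mathrm{GCV}/\sigma^2-Z\big)=L-2\Delta+2d(Z/n-1)-Zd^2/n^2 .$$
By the $\chi^2$ tail bound, $|Z/n-1|\le c\varepsilon/b$ with probability at least $1-e^{-x}$. For $d\le c\varepsilon n/b$, the last two terms then have total size at most $4c\varepsilon d/b$. Also $1\le(1-d/n)^{-2}\le1+3c\varepsilon$. If $c$ is small, (3) and (8) give
$$|\mathrm{GCV}/\sigma^2-Z-L|\le\tfrac\varepsilon3L+C\mathcal R(\varepsilon,x).$$
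Conclude as in part (a). ∎

## 5. Proof of Theorem 4

Take $\sigma=1$ and, until §5.3, $\mu=0$. We build independent blocks whose support sizes oscillate in $\lambda$ at different frequencies. We then choose $\lambda$ one digit at a time so that the fluctuations add up.

### 5.1 One block

Let $m$ be large, and define $\tau$ by $\mathbb P(|\xi|>\tau)=1/m$ for $\xi\sim N(0,1)$. Then $\tau^2\asymp\log m$. Let $M$ be a large multiple of 4, and put
$$\nu_l=\Big(\cos\tfrac{2\pi l}M,\ \sin\tfrac{2\pi l}M\Big),\qquad\mathcal P=\{\zeta\in\mathbb R^2:\langle\nu_l,\zeta\rangle\le1\ \text{for all }l\},\qquad\mathcal Q=[-1,1]^2+\tau^{-2}\mathcal P .$$
The polygon $\mathcal Q$ has edge normals $\nu_l$ and support values $h_l=\|\nu_l\|_1+\tau^{-2}\in[1,2)$.

A *block* is the design in $\mathbb R^m\times\mathbb R^m$ with the $m^2M$ columns $(\nu_{l,1}e_i,\ \nu_{l,2}e_{i'})/h_l$. Its polytope is
$$K=\{(u,v):(u_i,v_{i'})\in\mathcal Q\ \text{for all }i,i'\}\supset[-1,1]^{2m}.$$
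For every $\lambda\ge\tau$, the loss of a block is therefore at most $\sum_{i\le2m}(|z_i|-\tau)_+^2$. Given $|\xi|>\tau$, the overshoot is stochastically dominated by an exponential variable of rate $\tau$. Thus
$$\mathbb E\sup_{\lambda\ge\tau}L_\lambda^{\rm block}\le4/\tau^2. \tag{9}$$

We use the penalty levels $\lambda(s)=\tau+s/\tau$ for $0\le s\le s_*$. Write $\kappa_s=1+s/\tau^2$, $\mathbf 1=(1,1)$ and $\zeta_s=(\zeta-s\mathbf 1)/\kappa_s$. At $\zeta=(4,2)$ and $s=0$ we have $\|\zeta_s\|=\sqrt{20}$ and $\frac{d}{ds}\arg\zeta_s=-1/10$. So we can fix a small square $\mathcal U$ centred at $(4,2)$ and a small $s_*>0$, both independent of $m$ and $M$, such that $\zeta_s$ lies in the positive quadrant and
$$4\le\|\zeta_s\|\le5,\qquad0.09\le-\tfrac d{ds}\arg\zeta_s\le0.11\qquad(\zeta\in\mathcal U,\ 0\le s\le s_*). \tag{10}$$

Call a block *good* if exactly one noise coordinate in each half exceeds $\tau$ in absolute value, and these two absolute values form the vector $\tau\mathbf 1+\zeta/\tau$ with $\zeta\in\mathcal U$. Call it *bad* otherwise. Then $\mathbb P(\text{good})\le1/4$. On the good event, $\zeta$ has the sub-probability density
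$$c_m\exp\big(-\zeta_1-\zeta_2-\|\zeta\|^2/(2\tau^2)\big),\qquad\zeta\in\mathcal U,$$
where $c_m\to e^{-2}$ by Mills' ratio. On $\mathcal U$ this density is Lipschitz and bounded above and below, uniformly in large $m$.

On a good block, the fit at $\lambda(s)$ vanishes outside the two large coordinates. On those two it equals, up to signs,
$$\frac{\kappa_s}{\tau}\big(\zeta_s-\Pi_{\mathcal P}\zeta_s\big),$$
where $\Pi_{\mathcal P}$ is the projection onto $\mathcal P$.

To verify this, note that $\mathcal P$ and $\mathcal Q$ are convex and invariant under coordinate sign changes. So $\Pi_{\mathcal P}\zeta_s$ and $\zeta_s-\Pi_{\mathcal P}\zeta_s$ have nonnegative entries. The projection of the large pair onto $\lambda\mathcal Q$ is therefore $\lambda\mathbf 1+(\kappa_s/\tau)\Pi_{\mathcal P}\zeta_s$. Both of its entries are at least $\tau$, so all the other constraints defining $\lambda K$ hold automatically.

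Let $\chi(s)=1$ if the block is good and $\Pi_{\mathcal P}\zeta_s$ is interior to an edge of $\mathcal P$, and let $\chi(s)=0$ otherwise. On a good block, the divergence of the fit is almost surely $2-\chi(s)$. Hence
$$\Delta^{\rm block}_{\lambda(s)}=\chi(s)+q(s),\qquad q(s)=\kappa_s\langle\mathbf 1+\zeta/\tau^2,\ \zeta_s-\Pi_{\mathcal P}\zeta_s\rangle-2. \tag{11}$$
The function $q$ is bounded by $C$ and is $C$-Lipschitz in $s$.

**Lemma 10.** Let $\delta=10\pi/M$. For parameters in $[0,s_*]$:

1. $\operatorname{Var}(\chi(s+\delta)-\chi(s))\ge c$;
2. $\mathbb E(\chi(s)-\chi(s'))^2\le CM|s-s'|$;
3. $|\mathbb E\chi(s)-\mathbb E\chi(s')|\le C|s-s'|$.

*Proof.* The points outside $\mathcal P$ that project to the interior of an edge form $M$ half-strips. Let $\alpha(s)$ be the distance from $\arg\zeta_s$ to $(2\pi/M)\mathbb Z$. On a good block, $\chi(s)=1$ exactly when $\|\zeta_s\|\sin\alpha(s)<\tan(\pi/M)$. By (10), for large $M$,
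$$\alpha(s)\le0.2\pi/M\ \Longrightarrow\ \chi(s)=1\ \Longrightarrow\ \alpha(s)\le0.3\pi/M .$$

The first implication and the lower bound on the density give $\mathbb P(\chi(s)=1)\ge c$ for all $s$. Over a step $\delta$, the angle moves by between $0.9\pi/M$ and $1.1\pi/M$. So the second implication gives $\chi(s)\chi(s+\delta)=0$. The difference in part 1 thus takes each of the values $\pm1$ with probability at least $c$.

If $\chi(s)\ne\chi(s')$, then $\zeta_s$ lies within $C|s-s'|$ of one of the $2M$ rays bounding the half-strips. The upper bound on the density gives part 2.

Finally, $\zeta_s$ is obtained from $\zeta$ by a translation and a dilation, and the density of $\zeta$ is bounded and Lipschitz on a square. So the densities of $\zeta_s$ and $\zeta_{s'}$ are within $C|s-s'|$ in $L^1$. This gives part 3. ∎

### 5.2 Many blocks

Let $B$ be a large absolute constant divisible by 4. Form a block-diagonal design from $G$ groups of $N$ blocks each, where group $j$ uses $M_j=B^j$. The lasso decouples over the blocks. Put $\delta_j=10\pi/M_j$, and take $B$ large enough that $\sum_j\delta_j\le s_*$. Define the independent centred processes
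$$Z_j(s)=\sum_{\text{blocks in group }j}\big(\chi(s)-\mathbb E\chi(s)\big).$$
Set $s_0=0$, and let $s_j$ maximize $Z_j$ over $\{s_{j-1},\,s_{j-1}+\delta_j\}$. Put $\tilde\lambda=\lambda(s_G)$.

The variable $s_{j-1}$ is independent of $Z_j$. Lemma 10(1) and the inequality $\mathbb E|Y|\ge(\mathbb EY^2)^{3/2}/(\mathbb EY^4)^{1/2}$ give
$$\mathbb EZ_j(s_j)=\tfrac12\,\mathbb E|Z_j(s_{j-1}+\delta_j)-Z_j(s_{j-1})|\ge c\sqrt N ,$$
with $c$ independent of $B$.

Now condition on all groups other than $j$. The pair $(s_j,s_G)$ then takes one of two known values, and both satisfy $|s_G-s_j|\le2\delta_j/B$. Applying Lemma 10(2) to each of them gives
$$\mathbb E|Z_j(s_G)-Z_j(s_j)|\le C\sqrt{N/B}.$$
For $B$ large, it follows that
$$\mathbb E\sum_jZ_j(s_G)\ge cG\sqrt N. \tag{12}$$

Let $\mathcal G$ be the $\sigma$-field generated by the good/bad labels and the vectors $\zeta$ of the good blocks. Then $s_G$ is $\mathcal G$-measurable and takes finitely many values. By (11), for a block in group $j$,
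$$\mathbb E[\Delta^{\rm block}_{\lambda(s)}\mid\mathcal G]=\chi(s)+W(s),\qquad W(s)=\mathbf 1_{\rm good}\,q(s)+\mathbf 1_{\rm bad}\,a_j(s),$$
where $a_j$ is deterministic.

Stein's identity at fixed $s$ says that $\mathbb E\chi(s)+\mathbb EW(s)=0$. Solve this for $a_j(s)$ and use Lemma 10(3). It follows that $a_j$, and hence $W$, is bounded by $C$ and $C$-Lipschitz.

Let $Y(s)$ be the sum of $W(s)-\mathbb EW(s)$ over the $GN$ independent blocks. Bounding first moments by standard deviations,
$$\mathbb E\sup_s|Y(s)|\le\mathbb E|Y(0)|+\int_0^{s_*}\mathbb E|Y'(s)|\,ds\le C\sqrt{GN}.$$
Combining this with (12), for $G$ larger than an absolute constant,
$$\mathbb E\Delta_{\tilde\lambda}=\mathbb E\sum_jZ_j(s_G)+\mathbb EY(s_G)\ge c_0G\sqrt N ,$$
where $c_0>0$ is absolute.

By (9), $\mathbb EL_{\tilde\lambda}\le4GN/\tau^2$. Choose $N=\lfloor(c_0\tau^2/4)^2\rfloor$, which is positive for large $m$. Then
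$$\mathcal J:=\mathbb E\big(2\Delta_{\tilde\lambda}-L_{\tilde\lambda}\big)\ge c_0G\sqrt N\ge c\,G\log m. \tag{13}$$
The design has $n_0=2mNG$ rows, rank $n_0$, and $p_0\le NGm^2B^G$ columns.

For any design and any rule $\tilde\lambda$, identity (1) and the definition of $\hat\lambda$ give
$$2\,\mathbb E\Delta_{\hat\lambda}\ge\mathbb E\big(2\Delta_{\hat\lambda}-L_{\hat\lambda}\big)\ge\mathcal J. \tag{14}$$

**Proof of Theorem 4(b).** Let $m$ be a large constant and $G=\lfloor c\min(n,\log p)\rfloor$. For small $c$ we have $n_0\le n$ and $p_0\le p$. Pad the design with zero rows and repeated columns, which does not change the fits. The fit lies in a fixed space of dimension $n_0\le CG$, so Cauchy–Schwarz gives $\mathbb E\Delta_{\hat\lambda}\le(n_0\,\mathbb EL_{\hat\lambda})^{1/2}$. By (13) and (14), $\mathbb EL_{\hat\lambda}\ge cG$. Since $\mu=0$, we have $L_\lambda=0$ for large $\lambda$. ∎

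### 5.3 Proof of Theorem 4(a)

Take $m=2^G$ and $G=\lfloor c\log p\rfloor$, with $c$ small enough that $2p_0+1\le p$. Then (13) gives $\mathcal J\ge c\log^2p$. It remains to standardize the columns and make them linearly independent, while preserving this bound.

We use a continuity principle. Suppose that, along a sequence of designs and means, the error maps $z\mapsto f_\lambda(\mu+z)-\mu$ converge pointwise for each $\lambda>0$. These maps are 1-Lipschitz. So they converge locally uniformly, with a common linear growth bound, and their divergences converge weak-* in $L^\infty$. It follows that $\mathbb EL_\lambda$ converges. So does $\mathcal J$, when $\tilde\lambda$ is a fixed function of $z$ with finitely many positive values.

**Unit norms.** Double all columns $x_j$, and double $\tilde\lambda$. This leaves $\mathcal J$ unchanged. Now $\|x_j\|>1$ and $K\supset[-\frac12,\frac12]^{n_0}$. Add a coordinate with basis vector $e_0$, and use the columns
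$$e_0\qquad\text{and}\qquad\gamma_je_0\pm(1-\gamma_j)x_j,\qquad\gamma_j=\frac{\|x_j\|^2-1}{\|x_j\|^2+1}\in(0,1).$$
They all have norm 1. The face of the new polytope exposed by $e_0$ is $\{1\}\times K$.

Let $\mu=Te_0$. As $T\to\infty$, the residual converges to the projection of the noise onto $\lambda$ times this face. The error map therefore converges to $(z_0,z)\mapsto(z_0-\lambda,\ f_\lambda(z))$. In the limit, $\mathcal J$ decreases by $1+\mathbb E\tilde\lambda^2\le C\log p$. At $\lambda^\circ=2\sqrt{2\log p}$, the limiting risk is at most
$$1+8\log p+n_0\,\mathbb E\big(|\xi|-\sqrt{2\log p}\big)_+^2\le C\log p .$$
Fix $T$ so large that $\mathcal J\ge c\log^2p$ and $\mathbb EL_{\lambda^\circ}\le C\log p$.

**Linear independence.** Repeat the column $e_0$ until there are $p$ columns, and call them $x_1=e_0,x_2,\dots,x_p$. Add $p$ new coordinates, and replace $x_j$ by $(\sqrt{1-\epsilon^2}\,x_j,\ \epsilon e_j)$. These columns are linearly independent unit vectors. Let $\mu$ be $T$ times the first of them.

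For $\lambda>0$, every solution satisfies $\|\hat\beta\|_1\le\|y\|^2/(2\lambda)$. As $\epsilon\to0$, the objectives converge uniformly on bounded sets, and the limiting fit is unique. So the error maps converge to the previous ones, extended by zeros. For small $\epsilon$ we still have $\mathcal J\ge c\log^2p$ and $\mathbb EL_{\lambda^\circ}\le C\log p$.

For this design let $R=\mathbb EL_{\hat\lambda}$. By (14) and (6),
$$c\log^2p\le\mathbb E\Delta_{\hat\lambda}\le C\log p\,\big\{1+\sqrt R\,\log(e+R)\big\}.$$
Hence $R\ge c(\log p/\log\log p)^2$ for large $p$. ∎
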